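\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem*{main*}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbf{M}}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}

\begin{document}

\title{Isoperimetric inequalities above the asymptotic rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Gromov's isoperimetric gap conjecture fails for general Hadamard spaces, but is always true up to a power of the logarithm. There is a proper Hadamard space of asymptotic rank two with no linear isoperimetric inequality in any dimension $k\geq 2$. On the other hand, in every Hadamard space of asymptotic rank at most $k$, the $k$-cycles of mass $m$ have fillings of mass $O(m\log^{2k+2}m)$. For Hilbert geometries we prove the linear inequality, and determine its best constant up to a dimensional factor.
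\end{abstract}

\maketitle

\section{Introduction}

Nonpositively curved spaces are expected to behave like hyperbolic ones in dimensions above their rank. In this note, we determine to what extent this is true of their isoperimetric inequalities. Our result is:

\begin{main*}
\begin{enumerate}
\item There is a proper Hadamard space of asymptotic rank $2$ which contains, for every $k\geq2$, a sequence of $k$-cycles $T_i$ with $\M(T_i)\to\infty$ and
$$\Fill(T_i)\geq c_k\,\M(T_i)\log\M(T_i),\qquad c_k>0.$$
\item Let $k\geq 2$, and let $X$ be any Hadamard space of asymptotic rank at most $k$. Then there is a constant $A$ such that every $k$-cycle $T$ in $X$ satisfies
$$\Fill(T)\leq A\,\M(T)\,\log^{2k+2}\big(2+\M(T)\big).$$
\end{enumerate}
\end{main*}

Recall that a {\it Hadamard space} is a complete CAT(0) space. Its {\it asymptotic rank} is the supremum of the dimensions of those normed spaces whose unit ball embeds isometrically in some asymptotic cone, moving basepoints being allowed \cite{W11}. Our chains and cycles are the integral currents of Ambrosio and Kirchheim \cite{AK}. We write $\M(T)$ for the mass, $\|T\|$ for the mass measure, and $\Fill(T)$ for the infimum of $\M(S)$ over all $S$ with $\partial S=T$.

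Every Hadamard space satisfies the Euclidean inequalities
\begin{equation}\label{eq:eucl}
\Fill(T)\leq\gamma_k\,\M(T)^{1+1/k}
\end{equation}
for $k$-cycles, $k\geq1$, with $\gamma_k$ depending only on $k$ \cite{W05}. Below the asymptotic rank the exponent cannot be lowered \cite{W11}. The following goes back to Gromov \cite[Section 6.B]{G93}. We state it in the generality of \cite{LSU}.

\begin{conjecture*}
In a Hadamard space of asymptotic rank at most $k$, the $k$-cycles satisfy a linear inequality $\Fill(T)\leq A\,\M(T)$.
\end{conjecture*}

Part (1) of the {\bf Main Theorem} disproves this. Part (2) shows that the predicted jump of the exponent does nevertheless take place:

\begin{corollary}
In a Hadamard space of asymptotic rank at most $k$, where $k\geq2$, one has $\Fill(T)=O(\M(T)^{1+\delta})$ for $k$-cycles of large mass, for every $\delta>0$.
\end{corollary}

In Section \ref{sec:hilbert} we turn to Hilbert geometries, which are CAT(0) only in the case of ellipsoids. There the logarithm is not needed, and the best isoperimetric constant is comparable to the size of the largest almost flat simplex (Theorem \ref{thm:hilbert}).

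\begin{remark}
The linear inequality is known for symmetric spaces \cite{Le} and, with a constant depending on the density bound, for cycles of controlled density in proper spaces \cite{GL}. For arbitrary spaces and cycles, Wenger \cite{W11} proved $\Fill(T)=o(\M(T)^{1+1/k})$. In asymptotic rank two, the exponent $1+\delta$ was obtained for $2$-spheres by Dru\c{t}u--Lang--Papasoglu--Stadler \cite{DLPS}. Lang--Stadler--Urech \cite{LSU} obtained it for general cycles, assuming rank two and finite asymptotic Nagata dimension. Under the same dimension assumption, Peteranderl \cite{P} has announced the linear inequality in every rank. Part (2) needs no assumption on dimension or on local geometry.
\end{remark}

\begin{remark}
Gromov's conjecture is often stated only for proper spaces with a cocompact isometry group. Our example is not cocompact, and it has no bearing on that version.
\end{remark}

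\section{Cones over hyperbolic manifolds}\label{sec:cones}

We begin with part (1). For each $k\geq2$ there are closed oriented hyperbolic $k$-manifolds $\Sigma$ of arbitrarily large volume whose injectivity radius satisfies $\inj(\Sigma)\geq c\log\vol(\Sigma)$, where $c>0$ depends only on $k$. One can take principal congruence covers of a fixed arithmetic manifold \cite{BS,Mu}. List such manifolds as $\Sigma_1,\Sigma_2,\dots$, including a sequence with volume tending to infinity in every dimension $k\geq2$.

For $\Sigma=\Sigma_m$ put $L=L_m=\inj(\Sigma)/4$. After dividing distances by $L$, the manifold $\Sigma$ is negatively curved with injectivity radius $4>\pi$, hence CAT(1). So the Euclidean cone over it is CAT(0) \cite[II.4.16 and II.3.14]{BH}. Let $B_m$ be the closed ball of radius $L$ about the apex. This is a compact CAT(0) space, with metric
$$dt^2+(t/L)^2g_\Sigma,\qquad 0\leq t\leq L.$$
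Define $X$ by attaching the apex of $B_m$ to the point $m$ of the ray $[0,\infty)$, for every $m$. Then $X$ is a proper Hadamard space, and $t$ is the distance to the ray.

\begin{lemma}\label{lem:rank}
The asymptotic rank of $X$ is $2$.
\end{lemma}

\begin{proof}
The space $B_m$ contains a flat sector of angle $1$ and radius $L_m$, so the rank is at least $2$. Suppose that a $3$-dimensional ball embeds in an ultralimit of the spaces $\lambda_iX$, with $\lambda_i\to0$. It is not contained in the limit of the ray. So it has an interior point $x=(x_i)$ for which $t_i=t(x_i)$ satisfies $\lambda_it_i\geq2\delta$, for some $\delta>0$.

Write $x_i=(t_i,y_i)\in B_{m_i}$, and put $L=L_{m_i}$. A point $(t,y)$ within distance $t_i/2$ of $x_i$ has $t\in[t_i/2,3t_i/2]$ and $d_\Sigma(y,y_i)\leq L$. The $L$-ball about $y_i$ is isometric to a ball in a hyperbolic space $\mathbb H$. Two such points are at distance
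$$\sqrt{(t-t')^2+4tt'\sin^2(\theta/2)},\qquad\theta=d_\Sigma(y,y')/L\leq2.$$
Thus the ball $B(x_i,t_i/2)$ embeds in $\R\times(t_i/L)\mathbb H$ with a universal bi-Lipschitz constant. Since $\lambda_it_i/L\leq\lambda_i\to0$, the rescaled second factors converge to an $\R$-tree. So the open $\delta$-ball about $x$ embeds in the product of a line and an $\R$-tree. Compact subsets of this product have topological dimension at most $2$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:fill}
Let $T$ be the fundamental cycle of the level $t=L$ in $B_m$, and let $k=\dim\Sigma_m$. Then $\M(T)=\vol(\Sigma_m)$, and $\Fill(T)\geq L\,\M(T)/(k+1)$.
\end{lemma}

\begin{proof}
The first claim is clear from the metric. Let $\partial S=T$, and let $h$ be the $1$-Lipschitz function equal to $t$ on $B_m$ and to $0$ elsewhere. For almost every $s\in(0,L)$ we have $\partial(S|_{\{h>s\}})=T-T_s$, where $T_s$ is a cycle in the level $\{h=s\}$, and $\int_0^L\M(T_s)\,ds\leq\M(S)$. The radial projection of $\{h\geq s\}$ to this level is Lipschitz, and it kills $(k+1)$-currents. Hence $T_s$ is the fundamental cycle of the level, and has mass $(s/L)^k\vol(\Sigma_m)$. Integrating in $s$ gives the bound.
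\end{proof}

Since $L_m\geq\frac c4\log\vol(\Sigma_m)$, the two lemmas establish part (1).

\section{Proof of the upper bound}\label{sec:upper}

We now prove part (2) of the {\bf Main Theorem}. Fix $k\geq2$ and a Hadamard space $X$ of asymptotic rank at most $k$. In this section $c,C$ denote positive constants depending only on $k$.

The plan is to approximate a nearly minimal filling by large simplices, refill each simplex more efficiently, and absorb the result. For approximation through the nerve of a cover see \cite{BWY,LSU}, and for such a self-improvement in finite Nagata dimension see \cite{P}. We have no covers of bounded multiplicity. In their place we use random cells with exponentially distributed shifts, a device of Miller, Peng and Xu \cite{MPX}. The rank enters only through the following result \cite{W11}.

\begin{theorem*}[Wenger]
If $X$ is a Hadamard space of asymptotic rank at most $k$, then the supremum of $\Fill(T)$ over $k$-cycles of mass at most $m$ is $o(m^{1+1/k})$ as $m\to\infty$.
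\end{theorem*}

Let $\Delta$ be the standard $(k+1)$-simplex with the $\ell^1$ metric, and set
$$e(D)=D^{-(k+1)}\sup\big\{\Fill(g_\#\partial[\Delta]) : g:\Delta\to X\text{ is $D$-Lipschitz}\big\}.$$
These cycles have mass at most $CD^k$, so Wenger's theorem gives:

\vskip 5pt
\noindent{\bf Fact 1:} $e(D)\to0$ as $D\to\infty$.
\vskip 5pt

We will need to cover supports by few balls. The next lemma is of a standard type (compare \cite{AK,W05}), and we include its proof.

\begin{lemma}\label{lem:thick}
Let $T$ be a $k$-cycle.
\begin{enumerate}
\item[(a)] There is a chain $U$ such that $T'=T-\partial U$ satisfies $\M(T')+\M(U)\leq\M(T)$, and $\|T'\|(B(x,r))\geq cr^k$ for all $x\in\spt T'$ and $r\leq1$.
\item[(b)] There is a filling $S$ of $T$ with $\M(S)\leq2\Fill(T)$, such that $\|S\|(B(x,r))\geq cr^{k+1}$ for all $x\in\spt S$ and $r<d(x,\spt T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
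The integral $(k+1)$-currents are complete for the norm $\M(U)+\M(\partial U)$. Apply Ekeland's variational principle to $f(U)=\M(T-\partial U)+\M(U)$. We obtain $U$ with $f(U)\leq f(0)$ and
$$f(U)\leq f(U+W)+\tfrac12\big(\M(W)+\M(\partial W)\big)\quad\text{for all }W.$$
Fix $x\in\spt T'$. Let $T'_r$ be the restriction of $T'$ to $B(x,r)$, and let $\mu(r)>0$ be its mass. For almost every $r$, the current $T'_r$ is integral and $\M(\partial T'_r)\leq\mu'(r)$. By \eqref{eq:eucl}, the cycle $\partial T'_r$ has a filling $Q$, and $T'_r-Q$ has a filling $W$, with
$$\M(Q)\leq\min\{\mu,\,C(\mu')^{k/(k-1)}\},\qquad\M(W)\leq C\mu^{1+1/k}.$$
Testing with this $W$ gives $\mu\leq3\M(Q)+3\M(W)$. As long as $\mu$ stays below a small constant, the last term is at most $\mu/2$, and hence $(\mu^{1/k})'\geq c$. Integrating proves (a).

For (b), we may assume $T\neq0$, so that $\Fill(T)>0$. Apply Ekeland's principle to the mass on the set of fillings of $T$. This gives $S$ with $\M(S)\leq2\Fill(T)$ and $\M(S)\leq\M(S')+\frac12\M(S-S')$ for all fillings $S'$. Put $\mu(r)=\|S\|(B(x,r))$, and obtain $S'$ by replacing the part of $S$ in $B(x,r)$ by a filling of its boundary given by \eqref{eq:eucl}. We get $\mu\leq C(\mu')^{(k+1)/k}$ for almost every $r<d(x,\spt T)$, and we integrate as before.
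\end{proof}

The main step is the following.

\begin{lemma}\label{lem:absorb}
There is a constant $C_0=C_0(k)$ with the following property. Let $r>0$ and $N\geq3$. Let $T$ be a $k$-cycle whose support is compact, $\mathcal H^{k+1}$-null, and covered by at most $N$ balls of radius $r$. If
$$\Fill(T)\leq Nr^{k+1}\qquad\text{and}\qquad C_0(\log N)^{k+1}e(4r)\leq1,$$
then $\Fill(T)\leq C_0\,r\,(\log N)^k\,\M(T)$.
\end{lemma}

\begin{proof}
Take $S$ from Lemma \ref{lem:thick}(b), and let $Y=\spt S\supset\spt T$. The density bound shows that $Y$ is totally bounded, hence compact, and that $\mathcal H^{k+2}(Y)=0$. It also shows that a $2r$-separated set of points of $Y$, all farther than $r$ from $\spt T$, has at most $CN$ elements. So $Y$ is covered by balls $B(p_i,2r)$, $1\leq i\leq J$, with $J\leq CN$.

\vskip 5pt
\noindent{\it Random cells.} Let $s_1,\dots,s_J$ be independent exponential random variables of rate $\beta=r^{-1}\log(10J)$. For a parameter $\tau\in(0,r]$ and $x\in Y$, put
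$$f_i(x)=s_i-d(x,p_i),\qquad f=\max_if_i,\qquad I(x)=\{i:f_i(x)\geq f(x)-\tau\}.$$
We claim that, for each $x$ and each $j\geq0$,
\begin{equation}\label{eq:ties}
\mathbb P\big(|I(x)|\geq j+1\big)\leq(\beta\tau)^j.
\end{equation}
Condition on the set of indices of the $j$ largest values $f_i(x)$, and on all the remaining values. Let $v$ be the largest remaining value. The exponential law has no memory, so the $j$ differences $f_i(x)-v$ are independent, and each is a nonnegative constant plus an exponential variable of rate $\beta$. The event in \eqref{eq:ties} requires all of them to be at most $\tau$, which proves the claim.

By Fubini's theorem, the random variables
$$V_1=\Big(\frac r\tau\Big)^{k+1}\|S\|\{|I|\geq k+2\},\qquad V_2=\sum_{j=0}^k\Big(\frac r\tau\Big)^j\|T\|\{|I|\geq j+1\}$$
have expectations at most $C(\log N)^{k+1}\M(S)$ and $C(\log N)^k\M(T)$. These bounds do not depend on $\tau$.

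Now we choose $\tau$. If $k+3$ of the functions $f_i$ agree at a point of $Y$, then the corresponding vector of $k+2$ differences $s_i-s_{i_0}$ lies in a fixed Lipschitz image of $Y$ in $\R^{k+2}$. This image is a null set, so almost surely there is no such point. Similarly, almost surely no $k+2$ of the $f_i$ agree at a point of $\spt T$. By compactness we can take $\tau$ so small that, with probability at least $9/10$,
\begin{equation}\label{eq:generic}
|I|\leq k+2\ \text{ on }Y,\qquad|I|\leq k+1\ \text{ on }\spt T.
\end{equation}
Also, with probability at least $9/10$, all $s_i\leq r$. By Markov's inequality, we can fix the $s_i$ so that both events occur and $V_1,V_2$ are at most four times their expectations. Since $f\geq-2r$ on $Y$, we then have $d(x,p_i)\leq4r$ for all $i\in I(x)$.

\vskip 5pt
\noindent{\it Approximation by simplices.} Let $K$ be the subcomplex of the standard simplex in $(\R^J,\ell^1)$ formed by the faces of dimension at most $k+1$ whose points $p_i$ are pairwise within distance $8r$. Put
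$$a_i=\max\{0,\,1-(f-f_i)/\tau\},\qquad F=\frac{(a_1,\dots,a_J)}{a_1+\dots+a_J}.$$
The denominator is at least $1$. By \eqref{eq:generic}, the map $F$ is $(C/\tau)$-Lipschitz, sends $Y$ into $K$, and sends $\spt T$ into the $k$-skeleton. The constancy theorem gives $F_\#S=\sum n_\sigma[\sigma]$, an integral combination of the $(k+1)$-simplices of $K$. The set $\{|I|\leq k+1\}$ maps into the $k$-skeleton and contributes nothing. Therefore
$$\sum|n_\sigma|\leq Cr^{-(k+1)}V_1.$$

Let $b:K\to X$ send a probability vector to the barycenter of the corresponding measure on the $p_i$. Barycenters in a Hadamard space are $1$-Lipschitz for the $L^1$-Wasserstein distance \cite[Theorem 6.3]{St}. So $b$ is Lipschitz, and is $4r$-Lipschitz on each simplex. As $(bF)_\#T=\sum n_\sigma b_\#\partial[\sigma]$, we obtain
\begin{equation}\label{eq:inside}
\Fill((bF)_\#T)\leq Ce(4r)V_1\leq C(\log N)^{k+1}e(4r)\Fill(T).
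\end{equation}

\vskip 5pt
\noindent{\it The homotopy.} Let $H:[0,1]\times\spt T\to X$ be the geodesic homotopy from the inclusion to $bF$. Its tracks have length at most $4r$. By convexity of the metric,
$$d(H(t,x),H(t,x'))\leq d(x,x')+d(bF(x),bF(x')).$$
Consider the Borel subset of $\spt T$ on which $I(x)$ is a given set of $j+1$ indices. It is mapped by $F$ into a single $j$-simplex. So at $\|T\|$-almost every point of it, the differential of $F$ on the approximate tangent space of $T$ has a kernel of dimension at least $k-j$. The map $H(t,\cdot)$ stretches vectors in this kernel by at most $1$, and all vectors by at most $Cr/\tau$. The Jacobian of $H$ is thus at most $Cr(r/\tau)^j$ there. Summing over these subsets, the area formula \cite{AK} gives
\begin{equation}\label{eq:collar}
\M\big(H_\#([0,1]\times T)\big)\leq CrV_2\leq Cr(\log N)^k\M(T).
\end{equation}
This chain has boundary $(bF)_\#T-T$. Hence $\Fill(T)$ is at most the sum of the right sides of \eqref{eq:inside} and \eqref{eq:collar}. If $C_0$ is large, the first of these is at most $\frac12\Fill(T)$, and the lemma follows.
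\end{proof}

Fact 1 comes with no rate of convergence. We obtain one by applying Lemma \ref{lem:absorb} to the simplices themselves. Let $\lambda\geq3$ and $D=\lambda\rho$, and let $T=g_\#\partial[\Delta]$ with $g$ a $D$-Lipschitz map. Then $\M(T)\leq CD^k$ and $\Fill(T)\leq CD^{k+1}$. The support lies in $g(\partial\Delta)$, which is covered by $C\lambda^k$ balls of radius $\rho/4$. So we may take $r=\rho/4$ and $N=C\lambda^{k+1}$. For some $C_1=C_1(k)$, this yields:

\vskip 5pt
\noindent{\bf Fact 2:} If $\lambda\geq3$ and $C_1(\log\lambda)^{k+1}e(\rho)\leq1$, then $e(\lambda\rho)\leq C_1(\log\lambda)^k/\lambda$.
\vskip 5pt

Put $\alpha=(k+1)/(k+2)$. For $u\geq1$ write $u=\lambda u'$, where $\lambda=u^{(1+\alpha)/2}$ and $u'=u^{(1-\alpha)/2}$. Choose $u_0$ so that, for all $u\geq u_0$,
$$\lambda\geq3,\qquad C_1(\log\lambda)^{k+1}(u')^{-\alpha}\leq1,\qquad C_1(\log\lambda)^k/\lambda\leq u^{-\alpha}.$$
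By {\bf Fact 1}, there is $\rho_0$ with $e\leq u_0^{-\alpha}$ on $[\rho_0,\infty)$. So the inequality $e(u\rho_0)\leq u^{-\alpha}$ holds for $1\leq u\leq u_0$. For $u\geq u_0$, {\bf Fact 2} deduces it from the same inequality at $u'\in[1,u/3]$. By induction we have:

\vskip 5pt
\noindent{\bf Fact 3:} $e(\rho)\leq(\rho/\rho_0)^{-(k+1)/(k+2)}$ for all $\rho\geq\rho_0$.
\vskip 5pt

Finally, let $T$ be any $k$-cycle, of mass $m$. Write $T=T'+\partial U$ as in Lemma \ref{lem:thick}(a). By the density bound, $\spt T'$ is compact, has finite $\mathcal H^k$-measure, and is covered by at most $Cm$ balls of radius $2$. By \eqref{eq:eucl}, $\Fill(T')\leq Cm^{1+1/k}$. Set
$$N=C(2+m)^2,\qquad r=A_0(\log N)^{k+2},$$
where $A_0\geq\max\{2,\rho_0\}$ is so large that $C_0(4A_0/\rho_0)^{-\alpha}\leq1$. By {\bf Fact 3}, the hypotheses of Lemma \ref{lem:absorb} hold for $T'$. Hence
$$\Fill(T)\leq\M(U)+\Fill(T')\leq m+C_0A_0(\log N)^{2k+2}m,$$
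which completes the proof of the {\bf Main Theorem}.

\section{Hilbert geometries}\label{sec:hilbert}

Let $\mathcal C\subset\R^{n+1}$ be an open convex cone whose closure contains no line, and let $\Omega=\mathcal C\cap\{\ell_*=1\}$ be a bounded section, where $\ell_*$ is linear. Write $x\leq y$ if $y-x\in\overline{\mathcal C}$. The letter $\ell$ will range over the linear forms which are positive on $\mathcal C$. For $x\in\mathcal C$ put
$$\|u\|_x=\sup_\ell\frac{|\ell(u)|}{\ell(x)},\qquad|u|_x=\sup_\ell\frac{\ell(u)}{\ell(x)}-\inf_\ell\frac{\ell(u)}{\ell(x)}.$$
The Hilbert metric $d(x,y)=\log(\|y\|_x\|x\|_y)$ on $\Omega$ has Finsler norm $|\cdot|_x$, and straight segments are geodesics. Note that $|x|_x=0$ and $|u|_x\leq2\|u\|_x$, while $\|u\|_x\leq|u|_x$ if $\ell_*(u)=0$. Also $y\leq e^{d(x,y)}x$ for $x,y\in\Omega$. We write $[y]=y/\ell_*(y)$.

In this section currents have compact support, $1\leq k<n$, and constants depend only on $n$. Let $I_k\in[0,\infty]$ be the supremum of $\Fill(T)/\M(T)$ over nonzero $k$-cycles in $\Omega$. Let $w_k\in[0,\infty]$ be the supremum of those $w\geq0$ for which there are $v_0,\dots,v_{k+1}\in\mathcal C$ and $\ell_0,\dots,\ell_{k+1}$ with
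\begin{equation}\label{eq:flat}
\ell_i(v_i)=1,\qquad\ell_i(v_j)\leq e^{-w}\quad(i\neq j).
\end{equation}

\begin{theorem}\label{thm:hilbert}
We have $C^{-1}(1+w_k)\leq1+I_k\leq C(1+w_k)$. If the projective automorphism group of $\Omega$ is cocompact, then $I_k<\infty$ if and only if $\Omega$ contains no properly embedded $(k+1)$-simplex.
\end{theorem}

\begin{proof}
Given \eqref{eq:flat}, define
$$\psi(t)=\Big[v_0+\sum_{i\geq1}e^{t_i}v_i\Big]\quad(t\in[0,w]^{k+1}),\qquad\pi(x)=\Big(\log\frac{\ell_i(x)}{\ell_0(x)}\Big)_{i\geq1}.$$
Both maps are $2$-Lipschitz for the sup norm, and $\pi\psi$ is within $\log(k+2)$ of the identity. The image under $\psi$ of the boundary of the cube is a cycle of mass at most $Cw^k$. The image under $\pi$ of any filling of it has multiplicity one on a cube of side $w-2\log(k+2)$. This gives the lower bound.

For the upper bound, assume $w_k<\infty$. Sending $x$ to the John ellipsoid of $\|\cdot\|_x$, up to scale, embeds $\Omega$ quasi-isometrically in $\mathrm{SL}_{n+1}(\R)/\mathrm{SO}(n+1)$. The constants depend only on $n$, because $\sup_u\|u\|_x/\|u\|_y=\|y\|_x$. Lang and Schlichenmaier \cite{LS} proved that homogeneous Hadamard manifolds have finite Nagata dimension. Pulling back, we get constants $N,a$ such that, for every $R\geq1$, there is a cover of $\Omega$ by sets $U_i$ of diameter at most $(a-1)R$, with each $2R$-ball meeting at most $N$ of them.

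Choose $p_i\in U_i$, and put $\varphi_i=\max\{0,R-d(\cdot,U_i)\}$ and $\kappa=2a+3$. Let the $s_i$ be independent and uniform in $[0,R]$, and define
$$v_i(x)=(e^{\kappa\varphi_i(x)}-1)e^{s_i}p_i,\qquad y(x)=\sum_iv_i(x),\qquad\Phi(x)=[y(x)].$$
Call $i$ {\it active} at $x$ if $\varphi_i(x)>0$. At most $N$ indices are active, and they satisfy $d(x,p_i)\leq aR$. Hence $d(x,\Phi(x))\leq2aR$. Some $j$ has $\varphi_j(x)=R$, so for every active $i$ we have $y\geq e^{(\kappa-1)R}p_j\geq e^{2R}p_i$. Almost everywhere along a rectifiable current, therefore,
\begin{equation}\label{eq:dy}
dy=\kappa\sum_{i\text{ active}}(v_i+e^{s_i}p_i)\,d\varphi_i,\qquad\|v_i\|_y\leq1,\quad\|e^{s_i}p_i\|_y\leq e^{-R}.
\end{equation}
In particular $\Phi$ is $C$-Lipschitz. So are the maps $(1-\theta)x+\theta\Phi(x)$ for $\theta\in[0,1]$, since $\|u+u'\|_{x+x'}\leq\max\{\|u\|_x,\|u'\|_{x'}\}$. The linear homotopy then gives $\Fill(T-\Phi_\#T)\leq CR\,\M(T)$ for every $k$-cycle $T$.

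Now take $\eta$ with $e^{-R}\leq\eta<e^{-w_k}$, and fix $x$. For active $i$ put $\rho_i=\|v_i\|_{y-v_i}$, with $\rho_i=\infty$ if no other index is active. Call $i$ {\it light} if $\rho_i\leq\eta$, and {\it heavy} if $\rho_i\geq1/\eta$. When the other shifts are fixed, $\rho_i$ is proportional to $e^{s_i}$. So outside an event of probability at most $2N\log(1/\eta)/R$, every active index is light or heavy.

A heavy index $i$ has a form $\ell_i$ with $\ell_i(v_i)=1$ and $\ell_i(y-v_i)\leq\eta$. By the definition of $w_k$, at most $k+1$ indices are heavy. Choose an active index $i_0$, heavy if possible, and subtract $\kappa y\,d\varphi_{i_0}$ from \eqref{eq:dy}. This does not change $d\Phi$, and it removes the term $v_{i_0}$. If every active index is light or heavy, what remains is within $C\eta$ of a map of rank at most $k$. So for every filling $S$ of $T$, the area formula gives
$$\mathbb E\,\M(\Phi_\#S)\leq C\Big(\eta+\frac{\log(1/\eta)}R\Big)\M(S).$$
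Take $\eta=ce^{-w_k}$ with $c$ small, and then $R=C(1+w_k)$ with $C$ large. For some choice of shifts we get $\M(\Phi_\#S)\leq\frac12\M(S)$. Thus $\Fill(T)\leq CR\,\M(T)+\frac12\Fill(T)$, which is the upper bound.

For the last statement, suppose $w_k=\infty$, and take solutions of \eqref{eq:flat} with $w\to\infty$. Using automorphisms of $\mathcal C$, we can keep $x=\sum v_i$ in a compact subset of $\mathcal C$. Since $0\leq v_i\leq x$ and $\ell_i(x)\leq k+2$, a subsequence converges to a system with $\ell_i(v_j)=\delta_{ij}$. The limit vectors span a simplex with interior in $\Omega$ and boundary in $\partial\Omega$. Conversely, given such a simplex, take forms supporting $\mathcal C$ along its facets, and push its vertices slightly into $\mathcal C$. This shows that $w_k=\infty$.
\end{proof}

\section{Concluding remarks}

The logarithms in the two parts of the {\bf Main Theorem} have a common origin. In Section \ref{sec:cones}, a cycle of diameter at most $2L$ has mass exponential in $L$. In Section \ref{sec:upper}, the factor $\log N$ is the price of choosing among $N$ nearby centers. The two bounds leave the exact power open.

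\vskip 10pt
\noindent{\bf Question:} In a Hadamard space of asymptotic rank at most $k$, does every $k$-cycle of large mass $m$ have a filling of mass $O(m\log m)$?
\vskip 10pt

Our example relies on the singularities at the apices of the cones. We do not know whether the linear inequality can fail in a finite-dimensional Hadamard manifold with no lower curvature bound.

\end{document}
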